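\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}
\newtheorem{remark}[thm]{Remark}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dv}{div}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\Aff}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cM}{\mathcal M}
\newcommand{\qf}[1]{\langle #1\rangle}

\begin{document}

\title{Total linkage of quaternion algebras over finitely generated fields}
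\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a quaternion algebra over a finitely generated field of any characteristic is determined by its separable quadratic subfields. If the field is neither finite nor global, then a division algebra that contains all the separable quadratic subfields of a quaternion algebra $Q$ is already isomorphic to $Q$, and in characteristic $2$ the same holds for inseparable subfields. We also show that Pfister forms of any fold over two-dimensional global fields, and $3$-fold Pfister forms over rational function fields over global fields of characteristic not $2$, are determined by their separable quadratic splitting fields.

\medskip\noindent
\emph{Mathematics Subject Classification (MSC 2020):} 16K20; 11E81, 14F22.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a field. A quadratic field extension of $F$ embeds in a quaternion $F$-algebra exactly when it splits the algebra, and one may ask whether the list of these extensions determines the algebra. Two algebras with the same list are called totally linked. Over a global field, totally linked algebras are isomorphic by class field theory.

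Garibaldi and Saltman \cite{GS} showed that this fails over some fields of characteristic not $2$. In \cite{CDL}, Chapman, Dolphin and Laghribi constructed totally linked, non-isometric $n$-fold Pfister forms in characteristic $2$. They also showed that total separable linkage and total inseparable linkage are independent, and that neither is a symmetric relation. All of these examples are obtained from infinite towers of function fields. They asked over which fields total (separable or inseparable) linkage implies isometry, and they treated global fields and Laurent series fields over perfect fields.

Suppose now that $F$ is finitely generated of characteristic not $2$. Chernousov, Rapinchuk and Rapinchuk proved that the \emph{genus} of a quaternion algebra, that is, the set of isomorphism classes of algebras totally linked with it, is finite \cite{CRR13,CRR20}. It is trivial over rational function fields over global fields \cite{RR10}. For the function field of a curve with a rational point over a global field, Srimathy \cite{Sri} bounded the genus of a tame algebra by the $2$-torsion of the Tate--Shafarevich group of the Jacobian. Whether the genus is always trivial is \cite[Question 8.8]{RR20}, which is recorded as open in \cite{Tik}. These results compare two algebras at valuations, so they cannot separate algebras that differ by a locally trivial Brauer class.

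In this article we show that the genus is trivial over every finitely generated field, in every characteristic (Corollary \ref{cor:main}). More precisely, suppose that $F$ is neither finite nor global, and that $Q'$ is a quaternion division algebra not isomorphic to $Q$. We construct a separable quadratic extension that splits $Q$ but not $Q'$, and in characteristic $2$ an inseparable one as well (Theorem \ref{thm:main}). For $2$-fold Pfister forms this answers the question of \cite{CDL} for all finitely generated fields, and shows that none of the three phenomena found there occurs over such a field unless it is global.

The obstruction we use is not local. It is a higher-dimensional form of the selectivity of quadratic orders, studied by Chevalley and by Chinburg and Friedman \cite{CF}. We detect it on unions of horizontal and vertical subschemes of a model of $F$, an idea taken from Wiesend's class field theory \cite{KS}. In characteristic $2$ we express it through logarithmic derivatives, as in Samuel's inseparable descent \cite{Sam}. In other characteristics we need two parity statements in the spirit of Hecke's theorem on the different.

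Finally, we consider $n$-fold Pfister forms with $n\geq 3$. We settle the separable question for all $n$ over two-dimensional global fields, and for $n=3$ over rational function fields over finite and global fields of characteristic not $2$. We do not settle it for $n\geq 3$ over arbitrary finitely generated fields.

\section{Preliminaries on quaternion algebras and arithmetic schemes}

Throughout, $F$ is a field that is finitely generated over its prime field, and $Q,Q'$ are quaternion $F$-algebras. The \emph{Kronecker dimension} $d$ of $F$ is its transcendence degree, increased by $1$ in characteristic $0$. Thus $d\geq 2$ means that $F$ is neither finite nor global. Cohomology is \'etale. We refer to \cite{EKM} for quadratic forms and to \cite{CTS} for Brauer groups of schemes.

In characteristic not $2$ we write $Q=(a,b)$ and $Q'=(a',b')$. In characteristic $2$ we write $Q=[s,t]$ and $Q'=[s',t']$, where $[s,t]$ is generated by $i,j$ with
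$$i^2=s,\qquad j^2=t,\qquad ij+ji=1.$$
This is an Azumaya algebra over any ring of characteristic $2$ containing $s$ and $t$. There is an additive map $\Omega^1_F\to\Br(F)$ that sends $s\,dt$ to the class of $[s,t]$ and kills $\eta+C\eta$ for every closed form $\eta$, where $C$ is the Cartier operator \cite[\S9.2]{GSz}.

By a \emph{model} we mean a regular affine scheme $U=\Spec R$ of finite type over $\ZZ$, with function field $F$ and $\Pic U=0$, over which the presentations of $Q,Q'$ define Azumaya algebras $A,A'$. Models exist because the class group of a normal scheme of finite type over $\ZZ$ is finitely generated \cite{Kahn}. The ring $R$ is factorial, and every nonempty affine open subscheme of a model is a model. We shrink models freely.

We use the following standard facts.
\begin{enumerate}[(F1)]
\item Let $Y$ be a normal integral scheme of finite type over $\ZZ$, of positive dimension. The closed points that are inert in a connected \'etale double cover of $Y$ have density $1/2$ \cite{Ser}. If $Y$ dominates a scheme of positive dimension and of finite type over $\ZZ$, then the closed points having the same residue field as their image have density $1$, by point counting.
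\item A separable Hilbert subset of $k^m$, for a global field $k$, contains points with coordinates in any given ring of $S$-integers. It is dense in $\prod_v k_v^m$ for any finite set of places $v$ \cite{FJ}.
\item For a morphism $g$ of finite type to an integral noetherian scheme on which $2$ is invertible, the sheaves $R^ig_*\ZZ/2$ are locally constant and commute with base change over a dense open set \cite[Th.~finitude, 1.9]{SGA}.
\item A reduced affine scheme of finite type over $\ZZ$ and of pure dimension $1$ has finite Picard group. Hence the complement of finitely many closed points is a principal open subset.
\end{enumerate}

By an \emph{arithmetic curve} we mean $C=\Spec\cO_{L,S}$, where $L$ is a global field and $S$ is a finite nonempty set of places containing the archimedean ones. We call the places in $S$ the \emph{boundary places}. By Dirichlet's theorem, every invertible residue class modulo a nonzero ideal of $\cO(C)$ contains infinitely many prime elements.

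\begin{lemma}\label{lem:cft}
Let $C$ be an arithmetic curve on which $2$ is invertible, and let $\Delta$ be a finite set of closed points. Suppose that in every \'etale double cover of $C$ an even number of points of $\Delta$ are inert. Then there is an $f\in L^\times$ that is a square at every boundary place, and whose valuation at $P\in C$ is odd exactly when $P\in\Delta$.
\end{lemma}
\begin{proof}
By class field theory, $H^1(C,\ZZ/2)$ is dual to the quotient of the id\`ele group by $L^\times$, the squares and $\prod_{P\in C}\cO_P^\times$. The id\`ele having a uniformizer at each point of $\Delta$ and $1$ elsewhere is therefore trivial in this quotient.
\end{proof}

\section{Quadratic splitting fields of Azumaya algebras}

Let $U$ be a model, $W\subset U$ a locally closed subscheme and $U_1$ an open neighbourhood of $W$. For $\tau,\nu\in\cO(U_1)$, let $U_1'\to U_1$ be the double cover defined by $Z^2-\tau Z+\nu=0$, and let $p\colon W'\to W$ be its restriction. A right $A'$-module that is locally free of rank one has transition functions in $A'^\times$. Their reduced norms define a line bundle, which we call the reduced norm of the module.

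\begin{prop}\label{prop:module}
Suppose that $U_1'$ is regular at all points of $W'$, and that its generic fibre is a field $K$ that splits $Q'$. Then there is a vector bundle $\cM$ of rank $2$ on $W'$ with a right action of $A'$, such that $p_*\cM$ is locally free of rank one over $A'$ and has trivial reduced norm.
\end{prop}
\begin{proof}
Shrinking $U_1$ around $W$, we may assume that $U_1'$ is regular. Then $\Br(U_1')\to\Br(K)$ is injective, so the pullback of $A'^{\rm op}$ is the endomorphism algebra of a vector bundle of rank $2$ on $U_1'$. Its direct image on $U_1$ is an $A'$-module that is locally free of rank $4$ over $\cO$, hence locally free of rank one over $A'$. Its reduced norm is trivial because $\Pic U_1=0$. Now restrict to $W$.
\end{proof}

\begin{cor}\label{cor:norm}
In the situation of Proposition \ref{prop:module}, if $A'|_W\simeq\End(\mathcal E)$, then $\det\mathcal E$ is a norm from $\Pic W'$.
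\end{cor}
\begin{proof}
By Morita theory $\cM\simeq p^*\mathcal E^\vee\otimes\mathcal L$ for a line bundle $\mathcal L$ on $W'$. The reduced norm of $p_*\cM$ is $(\det\mathcal E)^{-1}\otimes\det p_*\mathcal L$. As $p_*\cO_{W'}$ is free, $\det p_*\mathcal L$ is the norm of $\mathcal L$.
\end{proof}

For the characteristic $2$ version, let $B$ be a commutative $\FF_2$-algebra, $D$ a derivation of $B$ with $D^2=0$, and $c\in B$ with $Dc=0$. Note that
\begin{equation}\label{eq:dlog}
D(Dg/g)=(Dg/g)^2\qquad\text{for all }g\in B^\times.
\end{equation}
Call $z\in[s,t]_B$ \emph{admissible} if $\Trd z=0$, $\Nrd z=c$, and $z$ is not a scalar modulo any maximal ideal.

\begin{lemma}\label{lem:u}
One can attach to each admissible $z$ an element $u(z)\in B$, compatibly with localization and with quotients by $D$-stable ideals, such that for all $g\in[s,t]_B^\times$
$$Du(z)+u(z)^2=Ds\,Dt,\qquad u(gzg^{-1})=u(z)+\frac{D\Nrd g}{\Nrd g}.$$
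\end{lemma}
\begin{proof}
Extend $D$ to $[s,t]_B$ by $Di=(Ds)j$ and $Dj=(Dt)i$. This respects the relations, and $D^2=\ad(r)$ for $r=Ds\,Dt\cdot ij$. We have $\Trd r=Ds\,Dt$. For any $y$ we have $\Trd(Dy)=D\Trd y$ and $\Trd(\bar y\,Dy)=D\Nrd y$, where $\bar y$ is the conjugate of $y$. These identities may be checked \'etale locally, on matrices.

\'Etale locally $z$ is a companion matrix. So its centralizer is $B[z]$, and the image of $\ad(z)$ is the orthogonal complement of $B[z]$ for the trace form. By the two identities, $Dz$ lies in this complement. Hence $Dz=[m,z]$ for some $m$, which is unique modulo $B[z]$. As $\Trd$ vanishes on $B[z]$, we may put $u(z)=\Trd m$.

The derivation $(D+\ad m)^2=\ad(r+Dm+m^2)$ kills $z$, so $r+Dm+m^2\in B[z]$. Taking traces gives the first formula. For $gzg^{-1}$ we may replace $m$ by $(Dg)g^{-1}+gmg^{-1}$, which gives the second.
\end{proof}

\begin{cor}\label{cor:riccati}
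In the situation of Proposition \ref{prop:module}, suppose that $F$ has characteristic $2$ and that $W=\Spec B$, with $D$ and $c$ as above. If $\tau|_W=0$ and $\nu|_W=c$, then $Du+u^2=Ds'\,Dt'$ has a solution in $B$.
\end{cor}
\begin{proof}
In local trivializations of $p_*\cM$, the element $Z$ acts by left multiplication by elements $z_\alpha$ of $A'$. They are admissible because $\cM$ is locally free over $W'$. On overlaps $z_\alpha=g_{\alpha\beta}z_\beta g_{\alpha\beta}^{-1}$, with $\Nrd g_{\alpha\beta}=n_\alpha/n_\beta$ for some units $n_\alpha$. The functions $u(z_\alpha)+Dn_\alpha/n_\alpha$ therefore glue, and they solve the equation by \eqref{eq:dlog}.
\end{proof}

\section{Function fields in characteristic two}

In this section $F$ has characteristic $2$ and $d\geq 2$. We assume that the Brauer classes of $Q'$ and $Q\otimes Q'$ are nonzero, and we let $\gamma$ denote either of them. For a derivation $D$ of $F$ with $D^2=0$, consider the equation
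\begin{equation}\tag{$E_\gamma$}
Du+u^2=\begin{cases}Ds'\,Dt'&\text{if }\gamma=[Q'],\\ Ds\,Dt+Ds'\,Dt'&\text{if }\gamma=[Q\otimes Q'].\end{cases}
\end{equation}
By \eqref{eq:dlog}, adding $Dg/g$ to a solution gives a solution.

\begin{lemma}\label{lem:pole}
Let $\cO$ be a discrete valuation ring of characteristic $2$ with uniformizer $\varpi$ and a derivation $D$. If $u$ lies in the fraction field and $Du+u^2\in\cO$, then $u\in\cO$ or $u+D\varpi/\varpi\in\cO$.
\end{lemma}
\begin{proof}
If $u$ has a pole of order $m>0$, then $2m\leq m+1$. So $u=y/\varpi$ with $y$ a unit. The terms of order $-2$ give $y^2\equiv yD\varpi\pmod\varpi$.
\end{proof}

\begin{prop}\label{prop:derivation}
There is a nonzero derivation $D$ of $F$ with $D^2=0$ for which neither of the two equations $(E_\gamma)$ has a solution in $F$.
\end{prop}
\begin{proof}
Kedlaya's theorem \cite[Theorem 1]{Ked} says that a geometrically reduced projective variety in positive characteristic has a finite map to projective space that is \'etale outside a hyperplane and sends a given divisor into that hyperplane. So we may take a model $R$ that is finite \'etale over $P=\FF_2[x_1,\dots,x_d]$. By the Quillen--Suslin theorem $R$ has a $P$-basis $(e_l)$. Write $\partial_i=\partial/\partial x_i$. For a large integer $N$ put
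\begin{gather*}
h_1=x_1+x_1^{2N},\qquad h_j=x_j+x_j^{4N}\quad(2\leq j\leq d),\\
g_i=h_{i+1}^2\quad(i<d),\qquad g_d=h_1^4,\qquad D=\sum_i g_i\partial_i .
\end{gather*}
The $g_i$ are squares, so $D^2=0$. They are monic of degree $n=8N$, in distinct variables. Let $I=(g_1,\dots,g_d)R$.

Let $\omega=\sum\omega_i\,dx_i$ be the form $s'dt'$ or $s\,dt+s'dt'$ that represents $\gamma$. The right side of $(E_\gamma)$ is $D(\omega(D))$. So the substitution $u\mapsto u+\omega(D)$ turns $(E_\gamma)$ into
\begin{equation}\label{eq:ric}
Du+u^2=\omega(D)^2 .
\end{equation}
Suppose that \eqref{eq:ric} has a solution $u\in F$. As $R$ is factorial, Lemma \ref{lem:pole} lets us assume that $u\in R$.

We first show that $u\in I$. The completion of $R$ at a maximal ideal containing $I$ is $\kappa[[h_1,\dots,h_d]]$ with $\kappa$ finite, and $\partial_i=\partial/\partial h_i$. There $u\equiv r\pmod I$ for a unique $\kappa$-combination $r$ of monomials of degree at most $3$ in $h_1$ and at most $1$ in each other $h_j$. Write $[\mu]$ for the coefficient of a monomial $\mu$ in $r$. Since $D(I)\subset I^2$ and $\omega(D)\in I$, equation \eqref{eq:ric} gives
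$$\sum_i g_i\,\partial_ir\equiv r^2\pmod{I^2}.$$
The module $I/I^2$ is free on the $g_i$. Comparing both sides, we get $[1]=[h_1]=0$ and
$$\partial_ir=[h_{i+1}]^2+[h_1h_{i+1}]^2h_1^2\quad(i<d),\qquad \partial_dr=[h_1^2]^2+[h_1^3]^2h_1^2 .$$
In particular no monomial of $r$ has two odd exponents. So $[h_1h_{i+1}]=0$ and $\partial_ir=[h_i]+[h_ih_1^2]h_1^2$ for all $i$. The equations for $i<d$ now give $[h_ih_1^2]=0$ and $[h_i]=[h_{i+1}]^2$. Hence $[h_1^3]=0$, and all $[h_i]$ vanish. The last equation gives $[h_1^2]=[h_dh_1^2]=0$. Thus $r=0$, and $u\in I$.

Define the degree of an element of $R$ as the largest total degree of its coordinates. Below, $O(1)$ denotes a bound independent of $N$. As $R/P$ is \'etale, $(e_l^2)$ is also a $P$-basis, so $2\deg u\leq\deg(u^2)+O(1)$. Also $\deg Du\leq\deg u+n+O(1)$ and $\deg\omega(D)^2\leq 2n+O(1)$. Hence $\deg u\leq n+O(1)$. Dividing the coordinates of $u$ by the $g_i$, we obtain $u=\sum g_i\eta_i$ with $\deg\eta_i=O(1)$. Equation \eqref{eq:ric} becomes
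$$\sum_i g_i^2(\partial_i\eta_i+\eta_i^2+\omega_i^2)+\sum_{i<j}g_ig_j(\partial_i\eta_j+\partial_j\eta_i)=0 .$$
The terms in brackets have degree $O(1)$. The monomials of degree less than $n$ in each variable form a basis of $P$ over $\FF_2[g_1,\dots,g_d]$. So for large $N$ every bracket vanishes. This says that $\eta=\sum\eta_i\,dx_i$ is closed and that $\omega=\eta+C\eta$. Then $\gamma=0$, a contradiction.
\end{proof}

For $d=2$ the foliation defined by $D$ has singularities of type $E_8$, and the local computation above reflects the factoriality of that singularity.

\begin{prop}\label{prop:char2}
There exist a separable and an inseparable quadratic field extension of $F$, each of which splits $Q$ but not $Q'$.
\end{prop}
\begin{proof}
Fix one of the two types, and suppose that every quadratic extension of that type that splits $Q$ also splits $Q'$. Let $D$ be as in Proposition \ref{prop:derivation}. We shall solve one of the equations $(E_\gamma)$ in $F$.

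\emph{A fibration.} The kernel of $D$ has index $2$ in $F$. Choose a $2$-basis $c=c_1,\dots,c_{d-1}$ of this kernel over $F^2$, and let $k$ be the algebraic closure of $\FF_2(c_1,\dots,c_{d-1})$ in $F$. Then $F/k$ is regular of transcendence degree $1$, and $Dk=0$. So we may take a model $U$ with a smooth morphism to a smooth affine variety $T=\Spec R_0$ with function field $k$, whose fibres are geometrically integral curves. We may assume that $D$ generates the relative tangent sheaf, that $c\in R_0$, and that $dc$ vanishes nowhere on $U$. Let $X$ be the generic fibre and $X_v$ the fibre over a closed point $v$.

By Tsen's theorem, after shrinking $U$ there is a finite extension $k'/k$ with $A\simeq M_2$ over $X_{k'}$. By (F1), the set $\mathcal T$ of closed points $v$ with $A|_{X_v}\simeq M_2(\cO(X_v))$ is dense in $T$. We may also assume that $A$ contains an element $\iota$ with $\Trd\iota=1$ and $a:=\Nrd\iota\notin k$. From now on we only shrink $T$.

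\emph{A bound on the fibres.} Choose $\sigma$ such that $\cO(X)$ is finite over $k[\sigma]$ and $F/k(\sigma)$ is separable. We may assume that $R$ has an $R_0[\sigma]$-basis $(e_l)$. The matrix expressing the $e_l^2$ in this basis has nonzero determinant, and we may assume that this holds in every fibre. Let $\deg$ denote the largest $\sigma$-degree of the coordinates. By Cramer's rule, $2\deg u\leq\deg(u^2)+O(1)$ for $u\in\cO(X_v)$, uniformly in $v$. Also $\deg Du\leq\deg u+O(1)$. Hence there is a finitely generated free direct summand $\mathcal V$ of the $R_0$-module $R$ whose image in each $\cO(X_v)$ contains all solutions of both equations $(E_\gamma)$ in $\cO(X_v)$.

\emph{A horizontal divisor.} For $b\in k\setminus k^2$, let $x\in X$ be a zero of $a^2+b^2+b$. Then $k(x)$ contains $\sqrt b=a(x)+b$, and $a(x)=b+\sqrt b$. So the characteristic polynomial of $\iota(x)$ has a root, and $A(x)$ is split. As $k(x)/k$ is inseparable, the differential of a local equation of $x$ vanishes at $x$. Hence the ideal of $x$ is $D$-stable. Varying $b$ gives infinitely many such points. Choose finitely many of them, so that no nonzero element of $\mathcal V\otimes k$ vanishes at all of them, and let $Y$ be their reduced closure in $U$. Shrinking $T$, we may assume that $Y$ is finite over $T$, that $A|_Y\simeq M_2(\cO(Y))$, and that $\mathcal V\to\cO(Y)$ is injective with free cokernel.

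Each equation $(E_\gamma)$ has only finitely many solutions in $\cO(Y)$. Indeed, take a normal projective model of a component of $Y$. Along each of its finitely many boundary divisors, $D$ increases pole orders by a bounded amount, so the solutions have bounded poles. They therefore lie in a finite-dimensional $\FF_2$-vector space.

\emph{Gluing.} Let $v\in\mathcal T$. Put $W=Y\cup X_v$ and $Y_v=Y\cap X_v$, as schemes. Then $D$ acts on $\cO(W)=\cO(Y)\times_{\cO(Y_v)}\cO(X_v)$. On the finite scheme $Y_v$, the two trivializations of $A$ differ by conjugation by some $g\in\mathrm{GL}_2(\cO(Y_v))$. Choose a prime element $\varpi\in\cO(X_v)$ congruent to $\det g$ on $Y_v$, and let $P_0$ be its zero. As $\mathrm{SL}_2(\cO(Y_v))$ is generated by elementary matrices, $g$ lifts to a matrix $\tilde g$ over $\cO(X_v)$ with determinant $\varpi$. Changing the trivialization on $X_v\setminus P_0$ by $\tilde g$, we get $A|_{W_0}\simeq M_2(\cO(W_0))$, where $W_0=W\setminus P_0$. Let $z_0=\left(\begin{smallmatrix}0&1\\c&0\end{smallmatrix}\right)\in A(W_0)$.

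A power of $\varpi$ equals $1$ on $Y_v$, and extends by $1$ over $Y$. So $W_0$ is closed in a principal open subset $U_1$ of $U$, say with ideal $J$. The trivialization of $A$ lifts modulo $J^2$. Hence there is a $z\in A(U_1)$ with $\tau=\Trd z\in J^2$ and $\nu=\Nrd z\equiv c\pmod{J^2}$. Adding an element of $J^2\iota$, we can make $\tau$ zero or nonzero, according to the chosen type.

At a point above $W_0$, the differential of $Z^2+\tau Z+\nu$ is $dc\neq0$. So the double cover $U_1'$ is regular there. The polynomial is irreducible over $F$: otherwise it would factor over the local ring of a point of $W_0$, with congruent roots, and $U_1'$ would be singular. It thus defines a field $K$ of the chosen type. This field embeds in $Q$, so by assumption it splits $Q'$.

Corollary \ref{cor:riccati} now gives $u'\in\cO(W_0)$ with $Du'+u'^2=Ds'\,Dt'$. Lemma \ref{lem:u} gives $u''=u(z_0)\in\cO(W_0)$ with $Du''+u''^2=Ds\,Dt$. On $X_v\setminus P_0$, the element $z_0$ is the conjugate by $\tilde g^{\pm1}$ of an admissible element of $A(X_v)$. So $u''+D\varpi/\varpi$ is regular at $P_0$. By Lemma \ref{lem:pole}, either $u'$ or $u'+u''$ is regular at $P_0$. Hence one of the equations $(E_\gamma)$ has a solution in $\cO(W)$.

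\emph{Conclusion.} By the finiteness on $Y$, there are a class $\gamma$, an element $u_Y\in\cO(Y)$ and a dense set of points $v$ for which $(E_\gamma)$ has a solution $u_v\in\cO(X_v)$ agreeing with $u_Y$ on $Y_v$. Each $u_v$ lies in the image of $\mathcal V$. So the class of $u_Y$ in the free module $\cO(Y)/\mathcal V$ vanishes at a dense set of points, and is zero. Thus $u_Y=u|_Y$ for some $u\in\mathcal V$. As $\mathcal V\otimes k(v)\to\cO(Y_v)$ is injective, $u$ restricts to $u_v$ on $X_v$. So $u$ satisfies $(E_\gamma)$ on a dense set of fibres, hence on $U$. This contradicts the choice of $D$.
\end{proof}

\section{Function fields in characteristic different from two}

In this section $F$ has characteristic not $2$ and $d\geq2$, and $2,a,b,a',b'$ are units on our models. Let $\xi,\xi'\in H^2(U,\ZZ/2)$ be the classes of $A,A'$. As $\Pic U=0$, this group embeds in $\Br(F)$, so $\xi=(a)\cup(b)$ and $\xi'=(a')\cup(b')$. We assume that $\xi'$ and $\xi+\xi'$ are nonzero, and we let $\gamma$ denote either of them.

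We first pass to a curve over a global field. The argument for ramified classes follows \cite{FSS} and \cite{Har}.

\begin{lemma}\label{lem:curve}
There are a global field $k\subset F$, a ring of $S$-integers $\cO_S$ of $k$, a model $U$ over $\cO_S$ and a closed subscheme $\cX\subset U$ with the following properties.
\begin{enumerate}[$(i)$]
\item $\cX$ is smooth over $\cO_S$, and its fibres are geometrically integral curves.
\item $\Omega^1_{\cX/\cO_S}$ is generated by one form $\omega$.
\item Both classes $\gamma$ are nonzero in $H^2(X,\ZZ/2)$, where $X=\cX_k$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a global field $k$ over which $F$ is regular, say of transcendence degree $m+1$. If $m=0$, take $\cX=U$ small enough. Otherwise, by the Matsusaka--Zariski theorem \cite[\S10.5]{FJ}, $F$ is regular over a subfield $k(t_1,\dots,t_m)$ of transcendence degree $m$. Shrinking $U$, we get a smooth morphism $g\colon U_k\to T$, where $T\subset\Aff^m_k$ is the complement of a divisor. We may assume that its fibres $X_t$ are geometrically integral curves, that $\Omega^1_{U_k/T}$ is free, and that (F3) holds over $T$. It suffices to find $t\in T(k)$ with $\gamma|_{X_t}\neq0$ for both $\gamma$, and then to spread out.

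Put $V=R^1g_*\ZZ/2$. The Leray sequence
$$H^0(T,V)\xrightarrow{\ d_2\ }H^2(T,\ZZ/2)\to H^2(U_k,\ZZ/2)\to H^1(T,V)$$
is exact and compatible with restriction to $t$. For $t$ in a suitable Hilbert set, the Galois group of $k$ surjects onto any given finite quotient of $\pi_1(T)$. So we may assume that $H^0(k,V_t)=H^0(T,V)$, and that if $\gamma$ has nonzero image in $H^1(T,V)$, then this image remains nonzero in $H^1(k,V_t)$. If instead $\gamma$ comes from $T$, then $\gamma|_{X_t}\neq 0$ provided that $\beta(t)\neq0$ for each of the finitely many $\beta$ with $g^*\beta=\gamma$. Each such $\beta$ is nonzero in $\Br(k(T))$.

If $\beta$ comes from $\Br(k)$, there is nothing to prove. Otherwise it ramifies along a prime divisor of $\Aff^m_k$, with closure $H$ in $\Aff^m_{\cO_S}$. Its residue is a connected \'etale double cover of a regular dense open subset of $H$, which we take disjoint from the closures of the other boundary components of $T$. By (F1), for infinitely many places $v$ this open set contains an inert point over $v$ with the same residue field as $v$. Lift this point to an $\cO_v$-point $t_v$ at which a local equation of $H$ has valuation $1$. Then $\beta(t_v)$ has nonzero residue, so $\beta(t)\neq 0$ for $t$ near $t_v$. Choose distinct places for the different $\beta$ and apply (F2).
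\end{proof}

\begin{lemma}\label{lem:point}
Let $0\neq h_0\in\cO(\cX)$, let $X^\circ\subset X$ be the locus where $h_0\neq0$, and let $X^\dagger\to X^\circ$ be a connected finite \'etale cover. For arbitrarily large even $e$ there is an $h\in\cO(\cX)$, with $h\equiv1\pmod{h_0}$, whose divisor on $X$ is a single closed point $y$ such that:
\begin{enumerate}[$(i)$]
\item $k(y)/k$ is separable of degree $e$, and the Galois group of its normal closure contains the alternating group $\mathfrak A_e$;
\item $A(y)$ and $A'(y)$ are split;
\item the fibre of $X^\dagger$ over $y$ is connected.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $r\in\cO(X)$ with $ar^2$ nonconstant. Then $A$ splits at the zeros of $ar^2-c^2$ for $c\in k^\times$, hence at infinitely many points, and likewise for $A'$. Take distinct $P_1,P_2\in X^\circ$ with $A(P_1)$ and $A'(P_2)$ split. By approximation, $A_{k(X)}$ has a pure element whose square $f_1$ has valuation $1$ at $P_1$ and $0$ at $P_2$. Choose $f_2$ for $A'$ symmetrically. Let $Y$ be the normalization of $X$ in $k(X)(\sqrt{f_1},\sqrt{f_2})$. Both algebras split on $Y$. Each quadratic subextension ramifies over $X^\circ$, so $Y$ is geometrically integral and $Y\times_XX^\dagger$ is irreducible.

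Let $\infty$ be the sum of the points at infinity of the regular projective model of $Y$. For large even $n$, let $\mathcal V$ be the Riemann--Roch space of $n\infty$, viewed as an affine space. For general $u\in\mathcal V$, the function $1+h_0u$ has an even number $e=n\deg\infty+4\deg\dv_X(h_0)$ of geometric zeros. Let $Y^\circ$ be the smooth locus of $Y\times_XX^\circ$. By Riemann--Roch there is a constant $c$, independent of $n$, such that $\mathcal V$ surjects onto the functions on any geometric effective divisor of $Y^\circ$ of degree at most $e-c$. So the zeros of a general $1+h_0u$ are simple and lie in $Y^\circ$.

For $l\leq e-c$, let $I_l$ be the variety of tuples consisting of some $u\in\mathcal V$ and $l$ distinct zeros of $1+h_0u$ in $Y^\circ$. It is an affine space bundle over an open subset of $(Y^\circ)^l$, so it is irreducible. The Galois group of $I_1$ over $\mathcal V$ is therefore $(e-c)$-transitive. It has index at most $c!$ in the symmetric group, so it contains $\mathfrak A_e$ for large $e$. In the same way $I_1\times_XX^\dagger$ is irreducible.

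By (F2) we can choose $u\in\mathcal V(k)$, integral over $\cO(\cX)$, that preserves this Galois group and this irreducibility. The zero of $1+h_0u$ is then a closed point of degree $e$, whose residue field has no intermediate subfields. Its image $y\in X$ has degree at least $e/4>1$, so it has the same residue field. Take $h=N_{Y/X}(1+h_0u)$.
\end{proof}

For a place $v\notin S$, we write $X_v$ for the fibre of $\cX$ and $\FF_v$ for the residue field.

\begin{prop}\label{prop:config}
After enlarging $S$, there are $h_x,h_y\in\cO(\cX)$ with $h_y\equiv1\pmod{h_x}$, a finite set $S'\supset S$ and a place $v\notin S'$ with the following properties.
\begin{enumerate}[$(a)$]
\item The zero scheme $x$ of $h_x$ is an arithmetic curve, finite \'etale over $\cO_S$. The zero scheme $y$ of $h_y$ over $\cO_{S'}$ is an arithmetic curve, finite \'etale over $\cO_{S'}$.
\item $x\cap X_v=\{w_1,w_2\}$ and $y\cap X_v=\{w_3,w_4\}$, where $w_1,w_3$ have degree $1$ and $w_2,w_4$ have odd degree over $\FF_v$.
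\item $w_1$ splits in every \'etale double cover of $x$, and $w_3$ splits in every \'etale double cover of $y$.
\item In every \'etale double cover of $X_v\setminus w_2$, the points $w_1,w_3$ are both split or both inert.
\item On $W=x\cup y\cup X_v$, the classes $\xi$ and $\xi'$ are those of line bundles $\ell$ and $\ell'$ obtained by gluing the trivial bundles on $x\cup y$ and $X_v$ by constants $c_i$, respectively $c_i'$, at the $w_i$. Here $c_1,c_3,c_1'$ are squares and $c_3'$ is not.
\end{enumerate}
\end{prop}
\begin{proof}
Let $G=(\ZZ/2)^4$, and let $\varphi\colon\pi_1(U)\to G$ be given by $a,b,a',b'$. Let $E$ be the product of two dihedral groups of order $8$. It is a central extension of $G$ by $E_0=(\ZZ/2)^2$, whose class pulls back to $(\xi,\xi')$. So $\varphi$ lifts to $E$ over a connected $U$-scheme exactly when $\xi$ and $\xi'$ vanish on it. Let $\chi_\gamma$ be the character of $E_0$ corresponding to $\gamma$, and put $E_\gamma=E/\ker\chi_\gamma$. As $X$ is an affine curve, there are a finite Galois extension $k_1/k$ and a lift $\rho_1$ of $\varphi$ over $X_{k_1}$.

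\emph{The curve $x$.} Apply Lemma \ref{lem:point} with $h_0=1$ and $X^\dagger=X$. We get $h_x$ and a point of even degree $e_1\geq6$, with $|\mathfrak A_{e_1}|>[k_1:k]$. Fix a point $x_0\in X(k^s)$ above it and put $L=k(x_0)$. There is a lift $\rho_x\colon\Gal(k^s/L)\to E$ of $\varphi$. Enlarge $S$ so that $x=\Spec\cO_{L,S}$ is \'etale over $\cO_S$ and $\rho_x$ is unramified on $x$. The set $S$ is now fixed. Since $x$ is principal, the Gysin sequence shows that both classes $\gamma$ remain nonzero on $X^\circ=X\setminus x$.

Let $X^*$ be the complement in $X_L$ of the points of $x_L$ other than $x_0$. The maximal elementary abelian $2$-cover of $X^*_{k^s}$ descends to a cover $X^\natural\to X^*$ with an $L$-point above $x_0$. Choose a connected finite \'etale Galois cover $X^\dagger\to X^\circ$, with group $\Gamma$, that dominates $X^\natural$ and trivializes $\rho_1$. We also require its field of constants to contain $k_1$, $L$, the fields cut out by $\rho_x$ and by $\rho_1$ at $x_0$, and the finitely many quadratic extensions of $L$ unramified outside $S$.

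\emph{The curve $y$.} Apply Lemma \ref{lem:point} to $h_0=h_x$ and $X^\dagger$. We get $h_y$ and a point of even degree $e_2>e_1$. Fix $y_0\in X(k^s)$ above it. Put $M=k(y_0)$, and let $\tilde M$ be its normal closure. Choose a lift $\rho_y\colon\Gal(k^s/M)\to E$, and then $S'$ such that $(a)$ holds and $\rho_y$ is unramified on $y$. The map $\Gal(k^s/M)\to\Gamma$ induced by $y_0$ is surjective. Let $\Omega_0$ be its kernel. Let $\Omega_1\subset\Omega_0$ be the subgroup on which all characters in $\Lambda=H^1(y,\ZZ/2)$ vanish, and put $\Omega=\Omega_1\cap\Gal(k^s/\tilde M)$. Note that $\rho_y(\Omega_0)\subset E_0$.

We claim that $(0,1)\in\rho_y(\Omega)$. If not, then $\chi=\chi_\gamma\rho_y$ vanishes on $\Omega$ for one of the two classes $\gamma$. The group $\Omega_1/\Omega$ is normal in $\Gal(\tilde M/M)$. It consists of even permutations, since the sign character lies in $\Lambda$. So it is trivial or equal to $\mathfrak A_{e_2-1}$, and in either case $\chi$ vanishes on $\Omega_1$. Hence $\chi$ agrees on $\Omega_0$ with some $\lambda\in\Lambda$. Twisting the map $\Gal(k^s/M)\to E_\gamma$ by $\lambda$, we obtain a homomorphism that factors through $\Gamma$ and lifts $\Gamma\to G$. Then $\gamma$ vanishes on $X^\circ$, a contradiction. So there is a $\sigma_2\in\Omega$ with $\rho_y(\sigma_2)=(0,1)$.

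\emph{The place $v$.} Let $N/k$ be a finite Galois extension containing $\tilde M$, the fields cut out by $\Lambda$ and $\rho_y$, and the fixed field of $\Omega_0$. The groups $\mathfrak A_{e_1}$ and $\mathfrak A_{e_2}$ are non-isomorphic simple groups of order greater than $[k_1:k]$. So the image of $\Gal(N/k_1)$ in the permutations of the conjugates of $x_0$ and $y_0$ contains $\mathfrak A_{e_1}\times\mathfrak A_{e_2}$. Choose $\sigma_1\in\Gal(N/k_1)$ that fixes $x_0$ and $y_0$ and acts on their other conjugates as cycles of the odd lengths $e_1-1$ and $e_2-1$. Raising $\sigma_1$ to a power of $2$, we may assume that it has odd order.

Put $\sigma=\sigma_1\sigma_2$. It acts on the conjugates of $x_0$ and $y_0$ as $\sigma_1$ does, and it fixes $k_1$. An element of odd order dies in every $2$-group, and it has a fixed point on every torsor under a finite abelian $2$-group. By the choice of $\sigma_2$, it follows that:
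\begin{itemize}
\item $\sigma$ is killed by $H^1(x,\ZZ/2)$, by $\Lambda$, by $\rho_x$, and by $\rho_1$ at both $x_0$ and $y_0$;
\item $\rho_y(\sigma)=(0,1)$;
\item $\sigma$ fixes a point of $X^\natural$ above $y_0$.
\end{itemize}
By Chebotarev's theorem, choose a prime of $N$ with Frobenius $\sigma$, lying over a place $v\notin S'$. Avoiding finitely many places, we may assume that $\rho_1$ and $X^\natural$ have good reduction at this prime. By (F3) we may also assume that the reduction of $X^\natural$ is geometrically the maximal elementary abelian $2$-cover of the reduction of $X^*$.

Let $w_1,w_3$ be the reductions of $x_0,y_0$. Then $(b)$ and $(c)$ hold, and the reduction of $X^*$ is $X_v\setminus w_2$. Every double cover of $X_v\setminus w_2$ becomes constant on the reduction of $X^\natural$, and $w_1,w_3$ both lift to rational points of this curve. This gives $(d)$.

As $v$ splits in $k_1$, the lift $\rho_1$ trivializes $(\xi,\xi')$ on $X_v$, while $\rho_x$ and $\rho_y$ trivialize it on $x\cup y$. By the Mayer--Vietoris sequence, $(\xi,\xi')|_W$ is the boundary of the element of $\bigoplus_iH^1(w_i,E_0)$ given by the differences of the trivializations. This difference is $(0,0)$ at $w_1$ and $(0,1)$ at $w_3$. By the Kummer sequence, the boundary of $(c_i)\in\bigoplus_ik(w_i)^\times/2$ is the class of the line bundle glued by the $c_i$. This gives $(e)$.
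\end{proof}

\begin{lemma}\label{lem:f}
There is an $f\in\cO(W)$ such that, for each component $C$ of $W$:
\begin{enumerate}[$(i)$]
\item $f|_C$ is a square at every boundary place of $C$;
\item $\dv(f|_C)$ is the sum of those of $w_1,w_3$ that lie on $C$ and of $2P_C$, where $P_C$ is not one of the $w_i$ and splits in the extension generated by $\sqrt{f|_C}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Apply Lemma \ref{lem:cft} to $(x,\{w_1\})$, $(y,\{w_3\})$ and $(X_v\setminus w_2,\{w_1,w_3\})$. This is allowed by $(c)$ and $(d)$, and it gives rational functions $f_x,f_y,f_v$. Multiplying by squares, we may assume that they have valuation $1$ at $w_1,w_3$ and $0$ at $w_2,w_4$, whenever these lie on the component in question. The main point is that they are squares at $w_2$ and $w_4$.

Compare the Hasse invariants of the forms $\Tr_{L/k}\qf{f_x}$ and $\Tr_{L/k}\qf{1}$. The forms are isometric at the places in $S$, and both are unimodular outside $S\cup\{v\}$. By the product formula their Hasse invariants agree at $v$, where the second form is unimodular. Over $k_v$ the first form is $\qf{\varpi}\perp\psi$, with $\varpi$ a uniformizer and $\psi$ the unimodular form coming from $w_2$. So $\det\psi$ is a square. An unramified extension of odd degree has square discriminant, so the norm of $f_x(w_2)$ to $\FF_v$ is a square. Hence $f_x(w_2)$ is a square. In the same way $f_y(w_4)$ is a square.

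By construction $f_v$ is a square at $w_2$. To treat $w_4$, let $h=h_xh_y$, whose divisor on $X_v$ is $w_1+w_2+w_3+w_4$. By $(c)$, $-1$ is a square in $\FF_v$. Hilbert reciprocity for the symbol $(f_v,h)$ shows that $f_v(w_4)$ is a square if and only if
$$\frac{f_v}{h}(w_1)\cdot\frac{f_v}{h}(w_3)=\prod_{i=1,3}\frac{(df_v/\omega)(w_i)}{(dh/\omega)(w_i)}$$
is a square in $\FF_v$. By $(a)$, $dh/\omega$ restricts to a unit on $x$ and on $y$. So both denominators are squares, by $(c)$.

For the numerators we use the residue theorem for Witt groups \cite{GHKS}. On a smooth projective curve over $\FF_v$, it says that the transfers of the second residues of a form, taken relative to a nonzero differential, add up to zero in the Witt group of $\FF_v$. Apply it to $\qf{f_v,-1}$ and $\omega$. The residues vanish at the boundary, where $f_v$ is a square, and at the points of $X_v$ other than $w_1,w_3$. Hence $\qf{(df_v/\omega)(w_1),(df_v/\omega)(w_3)}$ is hyperbolic, and the product of the numerators is a square. So $f_v(w_4)$ is a square.

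On each component $C$, let $\mathfrak m$ be the sum of those of $w_2,w_4$ that lie on $C$, and write $f_C$ for the function on $C$. Multiplying by a square, we may now assume that $f_C\equiv1\pmod{\mathfrak m}$. Its divisor is the sum of the prescribed points and of $2\mathfrak e$, for some divisor $\mathfrak e$ prime to $\mathfrak m$. The extension generated by $\sqrt{f_C}$ ramifies at $w_1$ or $w_3$, so it is linearly disjoint from the ray class field of $C$ modulo $\mathfrak m$. Hence the ray class of $\mathfrak e$ contains infinitely many primes $P_C$ that split in it. Multiplying $f_C$ by the square of a function congruent to $1$ modulo $\mathfrak m$, we achieve $(ii)$. The three functions now vanish at $w_1,w_3$ and equal $1$ at $w_2,w_4$, so they glue.
\end{proof}

\begin{prop}\label{prop:odd}
There is a quadratic field extension of $F$ that splits $Q$ but not $Q'$.
\end{prop}
\begin{proof}
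For a closed point $P$ of $W$ other than the $w_i$, lying on the component $C$, put $\theta(P)=1$ if $P$ splits in the extension generated by $\sqrt{f|_C}$, and $\theta(P)=-1$ otherwise. Extend $\theta$ multiplicatively to divisors.

Let $g=(g_C)$ be a family of rational functions on the components that are units at the $w_i$, and let $r_i$ be the ratio of the two values at $w_i$. Hilbert reciprocity for $(f|_C,g_C)$ on each $C$, together with Lemma \ref{lem:f}, gives
$$\theta(\dv g)=\Big(\frac{r_1}{v}\Big)\Big(\frac{r_3}{v}\Big).$$
Taking all $r_i=1$, we see that $\theta$ is a character of $\Pic W$. By $(e)$ we then have $\theta(\ell)=1$ and $\theta(\ell')=-1$.

By Dirichlet's theorem on $X_v$, we have $\ell\simeq\cO(P_0)$ for a point $P_0\in X_v$ other than the $w_i$. Let $W_0$ be the complement in $W$ of $P_0$ and the three points $P_C$. As $\theta$ is trivial on these points, it descends to $\Pic W_0$. Let $W_0'$ be the double cover $Z^2=f$. Its Picard group is generated by points away from the $w_i$, where the cover is \'etale. So $\theta$ is trivial on norms from $\Pic W_0'$.

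The classes $\xi$ and $\xi'$ come from $\Pic W_0$. Hence $A|_{W_0}\simeq\End(\mathcal E)$ and $A'|_{W_0}\simeq\End(\mathcal E')$, with $\det\mathcal E\equiv\ell$ and $\det\mathcal E'\equiv\ell'$ modulo squares. Since $\ell$ is trivial on $W_0$, we may twist $\mathcal E$ to have trivial determinant. It is then free, as $W_0$ is affine of dimension $1$.

By (F4), $W_0$ is closed in a principal open subset $U_1$ of $U$. Lift $\left(\begin{smallmatrix}0&1\\f&0\end{smallmatrix}\right)\in A(W_0)$ to a pure element $z\in A(U_1)$, and put $\tilde f=z^2$. On $W_0$ the function $\tilde f$ vanishes only at $w_1$ and $w_3$, and its restriction to $X_v$ has simple zeros there. So the cover $Z^2=\tilde f$ is regular above $W_0$, and $K=F(\sqrt{\tilde f})$ is a field. It embeds in $Q$. If it split $Q'$, then Corollary \ref{cor:norm} would give $\theta(\det\mathcal E')=1$. But $\theta(\det\mathcal E')=\theta(\ell')=-1$.
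\end{proof}

\section{Total linkage of quaternion algebras}

Following \cite{CDL}, we say that $Q$ is \emph{totally separably linked to} $Q'$ if every separable quadratic field extension of $F$ that splits $Q$ also splits $Q'$. If this holds in both directions, then $Q$ and $Q'$ are \emph{totally separably linked}. The inseparable notions, and the corresponding notions for Pfister forms, are defined in the same way. Via the norm form, statements about quaternion algebras are equivalent to statements about $2$-fold Pfister forms.

\begin{question}[{\cite[Question 5.1]{CDL}}]\label{q}
Over which fields does total separable linkage, or total inseparable linkage, of two Pfister forms force them to be isometric?
\end{question}

\begin{thm}\label{thm:main}
Let $F$ be a finitely generated field that is neither finite nor global, and let $Q,Q'$ be quaternion $F$-algebras. The following are equivalent.
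\begin{enumerate}[$(1)$]
\item $Q$ is totally separably linked to $Q'$.
\item $Q'$ is split or $Q'\simeq Q$.
\end{enumerate}
If $F$ has characteristic $2$, then these are also equivalent to:
\begin{enumerate}[$(3)$]
\item $Q$ is totally inseparably linked to $Q'$.
\end{enumerate}
\end{thm}
\begin{proof}
Clearly $(2)$ implies $(1)$ and $(3)$. If $(2)$ fails, then the classes of $Q'$ and $Q\otimes Q'$ are nonzero, and Proposition \ref{prop:char2} or Proposition \ref{prop:odd} applies.
\end{proof}

\begin{cor}\label{cor:main}
Let $F$ be any finitely generated field.
\begin{enumerate}[$(a)$]
\item Totally separably linked quaternion $F$-algebras are isomorphic. In particular, every quaternion division $F$-algebra has trivial genus.
\item Suppose that $F$ has characteristic $2$. Then total inseparable linkage of quaternion $F$-algebras implies isomorphism if and only if $F$ is not global.
\end{enumerate}
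\end{cor}
\begin{proof}
Over a finite field all quaternion algebras are split. Over a global field, two non-isomorphic algebras differ at some place, say with $Q$ split and $Q'$ not. A separable quadratic extension that splits at this place, and at no place where $Q$ ramifies, splits $Q$ but not $Q'$ (see \cite[\S6.4]{CDL}). A global field of characteristic $2$ has a unique inseparable quadratic extension, which splits all of its infinitely many quaternion algebras. In the remaining cases, apply Theorem \ref{thm:main} in both directions.
\end{proof}

\begin{remark}
The hypotheses of Theorem \ref{thm:main} are needed. The examples of \cite{GS} and \cite[\S5]{CDL} show that finite generation cannot be dropped. Over a global field, $Q$ is totally separably linked to $Q'$ whenever $Q$ ramifies at every place where $Q'$ does.
\end{remark}

\section{Linkage of Pfister forms}

We write $H^3(F)$ for $H^3(F,\ZZ/2)$ in characteristic not $2$, and for $H^1(F,\Omega^2_{\log})$ in characteristic $2$. A $3$-fold Pfister form $\pi$ is determined up to isometry by its class $e_3(\pi)\in H^3(F)$ \cite[\S16]{EKM}.

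\begin{lemma}\label{lem:local}
Let $\pi,\pi'$ be totally separably linked $n$-fold Pfister forms over $F$, where $n\geq2$. Then they are totally separably linked over the completion $F_v$ at any discrete valuation, and they have the same signature at any ordering.
\end{lemma}
\begin{proof}
Fix a vector $e$ with $\pi(e)=1$. A separable quadratic extension splits $\pi$ exactly when it is defined by the polynomial $\pi(Ze-z)$ for some vector $z$ independent of $e$. Approximating a vector over $F_v$ by one over $F$, and using Krasner's lemma, gives the first statement.

If $\pi$ is indefinite at an ordering, then it is split by $F(\sqrt c)$ for some positive non-square $c$. This field splits $\pi'$, and the ordering extends to it. So $\pi'$ is indefinite too, and the second statement follows by symmetry.
\end{proof}

\subsection{Pfister forms over two-dimensional global fields}

We use two results of Kato \cite[Theorems 0.7 and 0.8, \S1 and Proposition 5.2]{Kato} for a field $F$ of Kronecker dimension $2$. First, if $v$ is a discrete valuation whose residue field $\kappa$ is a global function field, then the residue map $H^3(F_v)\to\Br(\kappa)[2]$ is bijective and compatible with unramified extensions. Second, a class in $H^3(F)$ is zero if it vanishes over all such $F_v$ and over all real closures of $F$.

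\begin{thm}
Let $F$ be a finitely generated field of Kronecker dimension at most $2$ and let $n\geq1$. Then totally separably linked $n$-fold Pfister forms over $F$ are isometric.
\end{thm}
\begin{proof}
The case $n=1$ is trivial, and $n=2$ is Corollary \ref{cor:main}. If $n>d+1$, then $n$-fold Pfister forms over $F$ are classified by their signatures, and Lemma \ref{lem:local} applies. This leaves $n=3$ and $d=2$.

For $v$ as above, the residues of $e_3(\pi)$ and $e_3(\pi')$ are classes of quaternion algebras over the global field $\kappa$. Applying Lemma \ref{lem:local} to the unramified quadratic extensions of $F_v$, we see that these algebras are totally separably linked. So they are isomorphic. The signatures agree as well, hence $e_3(\pi)=e_3(\pi')$.
\end{proof}

\subsection{Pfister forms over rational function fields}

\begin{thm}
Let $\pi,\pi'$ be totally linked $3$-fold Pfister forms over a finitely generated field $F$ of characteristic not $2$. Then $e_3(\pi)+e_3(\pi')$ is unramified at every discrete valuation whose residue field is finitely generated of characteristic not $2$. If $F$ is purely transcendental over a finite or global field $k$, then $\pi\simeq\pi'$.
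\end{thm}
\begin{proof}
Let $v$ be such a valuation, with residue field $\kappa$. If $\pi$ is ramified at $v$, then $\pi_{F_v}\simeq\qf{1,-\varpi}\otimes\pi_0$, with $\varpi$ a uniformizer and $\pi_0$ unimodular. The residue of $e_3(\pi)$ is then the class of the reduction of $\pi_0$. An unramified quadratic extension splits $\pi$ exactly when its residue field splits this class. So if both forms are ramified, their residues are totally linked by Lemma \ref{lem:local}, and equal by Corollary \ref{cor:main}.

Suppose that $\pi$ is ramified and $\pi'$ is not. Then $\pi'$ is split by $F_v(\sqrt\varpi)$, so it is hyperbolic over $F_v$. Hence every quadratic extension of $\kappa$ splits the nonzero residue of $e_3(\pi)$. This contradicts Corollary \ref{cor:main}.

If $F$ is purely transcendental over $k$, it follows that $e_3(\pi)+e_3(\pi')$ comes from $H^3(k)$. This group is detected by the orderings of $k$, and these extend to $F$. So the class vanishes by Lemma \ref{lem:local}.
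\end{proof}

For the corresponding groups of type $G_2$ over a number field $k$, triviality of the genus was known over $k(x)$, and finiteness over $k(x_1,\dots,x_r)$ and over function fields of curves \cite[Theorem 8.14]{RR20}. Question \ref{q} remains open for $n\geq3$ over general finitely generated fields. Our proof for $n=2$ depends on the reduced norm line bundle of Proposition \ref{prop:module}, and we know no substitute for it for higher folds.

\begin{thebibliography}{99}

\bibitem{CDL} A.~Chapman, A.~Dolphin and A.~Laghribi, \emph{Total linkage of quaternion algebras and Pfister forms in characteristic two}, arXiv:1403.6682.

\bibitem{CRR13} V.~Chernousov, A.~Rapinchuk and I.~Rapinchuk, \emph{The genus of a division algebra and the unramified Brauer group}, Bull. Math. Sci. 3 (2013), 211--240.

\bibitem{CRR20} V.~Chernousov, A.~Rapinchuk and I.~Rapinchuk, \emph{The finiteness of the genus of a finite-dimensional division algebra, and some generalizations}, Israel J. Math. 236 (2020), 747--799.

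\bibitem{CF} T.~Chinburg and E.~Friedman, \emph{An embedding theorem for quaternion algebras}, J. London Math. Soc. 60 (1999), 33--44.

\bibitem{CTS} J.-L.~Colliot-Th\'el\`ene and A.~Skorobogatov, \emph{The Brauer--Grothendieck group}, Springer, 2021.

\bibitem{SGA} P.~Deligne, \emph{Cohomologie \'etale (SGA $4\frac12$)}, Lecture Notes in Math. 569, Springer, 1977.

\bibitem{EKM} R.~Elman, N.~Karpenko and A.~Merkurjev, \emph{The algebraic and geometric theory of quadratic forms}, Amer. Math. Soc., 2008.

\bibitem{FSS} B.~Fein, D.~Saltman and M.~Schacher, \emph{Brauer-Hilbertian fields}, Trans. Amer. Math. Soc. 334 (1992), 915--928.

\bibitem{FJ} M.~Fried and M.~Jarden, \emph{Field arithmetic}, 3rd ed., Springer, 2008.

\bibitem{GS} S.~Garibaldi and D.~Saltman, \emph{Quaternion algebras with the same subfields}, in: Quadratic forms, linear algebraic groups, and cohomology, Springer, 2010, 225--238.

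\bibitem{GHKS} W.-D.~Geyer, G.~Harder, M.~Knebusch and W.~Scharlau, \emph{Ein Residuensatz f\"ur symmetrische Bilinearformen}, Invent. Math. 11 (1970), 319--328.

\bibitem{GSz} P.~Gille and T.~Szamuely, \emph{Central simple algebras and Galois cohomology}, Cambridge Univ. Press, 2006.

\bibitem{Har} D.~Harari, \emph{M\'ethode des fibrations et obstruction de Manin}, Duke Math. J. 75 (1994), 221--260.

\bibitem{Kahn} B.~Kahn, \emph{Sur le groupe des classes d'un sch\'ema arithm\'etique}, Bull. Soc. Math. France 134 (2006), 395--415.

\bibitem{Kato} K.~Kato, \emph{A Hasse principle for two dimensional global fields}, J. Reine Angew. Math. 366 (1986), 142--183.

\bibitem{Ked} K.~Kedlaya, \emph{More \'etale covers of affine spaces in positive characteristic}, J. Algebraic Geom. 14 (2005), 187--192.

\bibitem{KS} M.~Kerz and A.~Schmidt, \emph{Covering data and higher dimensional global class field theory}, J. Number Theory 129 (2009), 2569--2599.

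\bibitem{RR10} A.~Rapinchuk and I.~Rapinchuk, \emph{On division algebras having the same maximal subfields}, Manuscripta Math. 132 (2010), 273--293.

\bibitem{RR20} A.~Rapinchuk and I.~Rapinchuk, \emph{Linear algebraic groups with good reduction}, Res. Math. Sci. 7 (2020), no.~28.

\bibitem{Sam} P.~Samuel, \emph{Lectures on unique factorization domains}, Tata Institute, 1964.

\bibitem{Ser} J.-P.~Serre, \emph{Zeta and $L$ functions}, in: Arithmetical algebraic geometry, Harper and Row, 1965, 82--92.

\bibitem{Sri} S.~Srimathy, \emph{The genus of division algebras over discrete valued fields}, J. Th\'eor. Nombres Bordeaux 37 (2025), 535--567.

\bibitem{Tik} S.~Tikhonov, \emph{Genus of quaternion algebras over formally real fields}, arXiv:2610.05392.

\end{thebibliography}

\end{document}
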